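# Coexistence of ac, sc and pp spectrum in any order for analytic quasi-periodic potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every Diophantine frequency we construct real analytic potentials whose 1D quasi-periodic Schrödinger operators have absolutely continuous, singular continuous and pure point spectrum on consecutive energy intervals, in any finite order given in advance. They come from solving an inverse problem for the Lyapunov exponent near the critical almost Mathieu operator.

## 1. Introduction and Results

### 1.1. Quasiperiodic Schrödinger operators

A real analytic *potential* $V$ on $\mathbb T=\mathbb R/\mathbb Z$, an irrational *frequency* $\alpha$ and a *phase* $x$ define an operator on $\ell^2(\mathbb Z)$:
$$(H_{V,\alpha,x}\psi)_m=\psi_{m+1}+\psi_{m-1}+V(x+m\alpha)\psi_m .$$
Its spectrum $\Sigma_V$ is the same for all phases. The frequency is *Diophantine* if $\operatorname{dist}(k\alpha,\mathbb Z)\ge\kappa|k|^{-\sigma}$ for some $\kappa,\sigma>0$ and all $k\ne0$.

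Consider a word $\mathsf t_1\dots\mathsf t_N$ in the letters ac, sc, pp (absolutely continuous, singular continuous, pure point). We say that the operator has this *phase diagram* if $\Sigma_V$ is covered by disjoint compact intervals $I_1<\dots<I_N$, each meeting $\Sigma_V$, and for almost every $x$ the spectrum in $I_i$ is purely of type $\mathsf t_i$. The coexistence problem asks which words occur. Two results frame it.

*The almost Mathieu operator:* for $V=2\lambda\cos2\pi x$ and Diophantine $\alpha$, one letter suffices. It is ac for $0<\lambda<1$ and pp for $\lambda>1$ [J], and sc for $\lambda=1$ [GJLS, AK].

*Typical potentials, Avila's global theory* [A1, A2]: energies in the spectrum are subcritical, critical or supercritical. A typical potential has no critical energy. For typical frequencies, and using [BG], its diagram is then a finite word in ac and pp.

Both of these letters can appear in one operator. Bourgain [Bo] gave two-frequency examples. Avila [A1] obtained arbitrarily many alternations near the critical almost Mathieu operator. Bjerklöv and Krikorian [BK] obtained coexistence for peaky potentials and frequencies near rationals. Exact mobility edges are found in [WXYZZ]; see also [FK, Bj].

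Much less is known about the third letter. It has been combined with the others by using Liouville frequencies [Zh], unbounded potentials [LXLS], or hopping terms with zeros [WZ]. To our knowledge, no analytic potential was known for which sc spectrum coexists with another type at a Diophantine frequency and almost every phase.

### 1.2. Main results

We show that there is no restriction on finite phase diagrams.

**Theorem A.** *Let $\alpha$ be Diophantine and let $\mathsf t_1\dots\mathsf t_N$ be any word in ac, sc, pp. There is an even real analytic potential $V$ such that $H_{V,\alpha,x}$ has this phase diagram. The eigenfunctions in the pp intervals decay exponentially.*

**Remark 1.** In particular, all three spectral types coexist for an analytic potential at the golden mean.

**Remark 2.** The potential can be taken arbitrarily close to $2\cos2\pi qx$, for a suitable integer $q$. The sc intervals consist of critical energies and gaps.

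Theorem A follows from an inverse theorem, in which the Lyapunov exponent $L_V$ is prescribed exactly on finitely many bands. Put $V_0=2\cos2\pi x$ and $\hbar=2\pi\alpha$, and define
$$D_j=\{E\in\mathbb C:|E-4+(2j+1)\hbar|\le\hbar/2\},\quad \mathcal D=\bigcup_{0\le j<N}(\pm D_j),\quad I=[-4+2N\hbar,\,4-2N\hbar].$$

**Theorem B.** *Fix $N,\kappa,\sigma$. Let $\alpha>0$ be small enough and satisfy*
$$\operatorname{dist}(l/\alpha,\mathbb Z)\ge\kappa\alpha^{2\sigma}|l|^{-\sigma}\qquad(l\ne0).\tag{1.1}$$
*Let $f$ be holomorphic near $\mathcal D$, continuous on $I$, and real at real points. Let $\varepsilon>0$. Then there is an analytic arc $s\mapsto V_s$ of even real analytic potentials through $V_0$ such that, for small real $s$:*

1. *$\Sigma_{V_s}$ lies in $\mathcal D\cup I$, and meets $I$ and each disc $\pm D_j$;*
2. *$L_{V_s}=\max(0,sf)$ on $\Sigma_{V_s}\cap\mathcal D$, and an energy there is subcritical, critical or supercritical according as $sf$ is negative, zero or positive;*
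3. *$|L_{V_s}-\max(0,sf)|\le\varepsilon|s|$ on $\Sigma_{V_s}\cap I$.*

### 1.3. Dynamics of cocycles and spectral theory

The proof rests on two observations.

*One function decides the regime.* For $V$ near $V_0$, the regime of an energy is given by the sign of a holomorphic function $w_V(E)$ (Section 2). Producing ac or pp spectrum is an open condition. To produce sc spectrum we make $w_V$ vanish identically on a band, which imposes infinitely many conditions. We work with potentials analytic in a narrow strip. The domain of $w_V$ is then disconnected, so $w_V$ can vanish on one component and not on another.

*The equation should be posed on a moving boundary.* The equation $w_V=0$ is ill posed on a fixed small domain, where its derivative in $V$ is compact. The natural domain moves with $V$. Its boundary is traced by an eigenvalue of the non-self-adjoint operator whose phase lies on the edge of the strip. In Section 3 we construct this eigenvalue with no loss of regularity. In Section 4 we use it as a boundary coordinate, after which the ordinary implicit function theorem applies.

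### 1.4. On the origin of the tools

The function $w_V$ and the computation in Lemma 2.1(ii) come from Avila [A1], who used them to produce alternations. The reduction of a Landau band to an effective operator is due to Helffer and Sjöstrand [HSj]; we give a short proof of the version needed here. The iteration in Appendix B follows [BLS, P]. Proposition 3.3 uses a device from Wiman–Valiron theory. Proposition 2.4 is a duality argument in the spirit of [GJLS].

Our potentials depend on the frequency. We do not decide whether an analytic potential can have infinitely many alternations.

## 2. Criteria for ac, pp and sc spectrum

### 2.1. Background

*Norms.* Let $\mathcal P_h$ be the complex Banach space of even functions $V=\sum\hat V_ke^{2\pi ikz}$ with
$$\|V\|_h=\sum(1+|k|)e^{2\pi h|k|}|\hat V_k|<\infty .$$
A Fourier series is called *real* if its coefficients are real. For $|\operatorname{Im}z|\le h$ we write $H_z=H_{V,\alpha,z}$, and $H$ denotes this family of matrices. If $V$ is real, then
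$$\overline{H_z(m,m')}=H_{-\bar z}(-m,-m').\tag{2.1}$$
For a family $A$ of matrices put $\operatorname{Tr}A=\int_0^1A_{x+ih}(0,0)\,dx$.

*Cocycles.* Let $L_V(E,y)$ be the Lyapunov exponent of $\begin{pmatrix}E-V(\cdot+iy)&-1\\1&0\end{pmatrix}$ over the rotation by $\alpha$, and let $L_V(E)=L_V(E,0)$. We use the following facts from [A1].

- The function $y\mapsto L_V(E,y)$ is even, convex and piecewise affine, with slopes in $2\pi\mathbb Z$. Its right slope at $0$, divided by $2\pi$, is the *acceleration*.
- If $L_V(E,y)>0$, the cocycle is uniformly hyperbolic (UH) at height $y$ if and only if this function is affine near $y$.
- For real $V$ and $E$, the cocycle is UH at height $0$ if and only if $E\notin\Sigma_V$.

An energy in $\Sigma_V$ is *supercritical* if $L_V(E)>0$. Otherwise it is *subcritical* if the acceleration is zero and *critical* if it is positive.

Write $L_0=L_{V_0}$ and $\Sigma_0=\Sigma_{V_0}$. Since $L_{V_0}(E,y)=2\pi|y|$ for large $|y|$, these facts give
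$$L_{V_0}(E,y)=\max(L_0(E),2\pi|y|)\quad(E\in\mathbb C),\qquad L_0=0\text{ on }\Sigma_0 .\tag{2.2}$$

*Green's function.* At a UH height $y$, the operator $E-H_{x+iy}$ is invertible. The entries of its inverse are $O(e^{-c|m-m'|})$ for every $c<L_V(E,y)$. If the height $h$ is UH, the standard variation formula reads
$$\tfrac d{ds}L_{V+sW}(E,h)\big|_{s=0}=-\operatorname{Re}\operatorname{Tr}\big(W(E-H)^{-1}\big).\tag{2.3}$$
We also use the Thouless formula $L_0(E)=\int\log|E-E'|\,d\nu(E')$, where $\nu$ is the density of states of $V_0$.

### 2.2. The function $w_V$

Let $\mathcal U=\{E\in\mathbb C:L_0(E)<h\}$, a bounded neighborhood of $\Sigma_0$. Uniform hyperbolicity is an open condition. Hence, by (2.2), for $V$ near $V_0$ and $E\in\overline{\mathcal U}$, the cocycle is UH with slope $2\pi$ at all heights in $[h/2,h]$. For $V=V_0+W$ define the holomorphic function
$$w_V(E)=-\int_0^1\operatorname{Tr}\big(W(E-H_{V_0+sW})^{-1}\big)\,ds .\tag{2.4}$$
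By (2.1), it is real when $V$ and $E$ are real.

**Lemma 2.1.** *(i) Let $V$ be real and near $V_0$. Then $L_V=\max(0,w_V)$ on $\Sigma_V$. An energy in $\Sigma_V$ is subcritical, critical or supercritical according as $w_V$ is negative, zero or positive. In the last two cases the acceleration is one.*

*(ii) At $V=V_0$ we have $\operatorname{Tr}(E-H)^{-1}=0$ on $\mathcal U$. Every real polynomial in $E$ is the derivative of $w_V$ at $V_0$ in the direction of a real even trigonometric polynomial.*

*Proof.* (i) By (2.3), $L_V(E,h)=w_V(E)+2\pi h$. Convexity and quantization then give $L_V(E,y)=\max(L_V(E),w_V(E)+2\pi|y|)$. If $L_V(E)>\max(0,w_V(E))$, the cocycle is UH at height $0$. The claims follow.

(ii) The function $(E-H_z)^{-1}(0,0)$ is holomorphic and periodic for $\operatorname{Im}z>h/2$. Let $X=\operatorname{diag}(e^{2\pi i(z+m\alpha)})$ and let $\Delta_0$ be the hopping part of $H$. For large $\operatorname{Im}z$,
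$$(E-H)^{-1}=-\sum_{n\ge0}\big(X(E-\Delta_0-X)\big)^nX .$$
Thus the function equals $-\sum_{k\ge1}p_k(E)e^{2\pi ikz}$, where $p_k$ is monic of degree $k-1$, and real by (2.1). Its mean is zero, and the derivative of $w_V$ in the direction $2\cos2\pi kz$ is $p_k$. ∎

### 2.3. Criteria for ac and pp spectrum

In the next three statements $\alpha$ is Diophantine and $J$ is a compact interval whose endpoints are not in $\Sigma_V$.

**Theorem 2.2** (Avila [A2]; see also [Ge]). *Let $V$ be real analytic. If every energy of $\Sigma_V\cap J$ is subcritical, the spectrum in $J$ is purely ac for almost every phase.*

**Theorem 2.3** (Han–Schlag [HS, Theorem 1.6 and Remark 1.9]; Ge–Jitomirskaya [GJ]). *Let $V$ be even and real analytic. If every energy of $\Sigma_V\cap J$ is supercritical with acceleration one, then for almost every phase the spectrum in $J$ is pure point, with exponentially decaying eigenfunctions.*

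### 2.4. Criterion for sc spectrum

**Proposition 2.4.** *Let $V=V_0+W\in\mathcal P_h$ be real, with $W$ small enough. If every energy of $Z=\Sigma_V\cap J$ is critical, the spectrum in $J$ is purely sc for almost every phase.*

*Proof.* By [AFK], for almost every $E$ with $L_V(E)=0$ the cocycle is analytically conjugate to a cocycle of rotations. Schrödinger cocycles are homotopic to a constant, so such an energy has acceleration zero. Hence $Z$ is a null set and carries no ac spectrum. It remains to exclude eigenvalues.

*Step 1: the dual Wronskian.* For $E\in\Sigma_V$ consider
$$\sum_l\hat V_l\,\xi_{k+l}+2\cos2\pi(\theta+k\alpha)\,\xi_k=E\xi_k,\qquad \|\xi\|:=\sup_ke^{-3h|k|}|\xi_k|<\infty.\tag{2.5}$$
On solutions, the form
$$\omega(\xi,\xi')=\sum_{k\ge0>l}\hat V_{k-l}(\xi_k\xi'_l-\xi_l\xi'_k)$$
does not change when the cut between $-1$ and $0$ is moved.

For $W=0$, (2.5) is the almost Mathieu equation. Its transfer matrices are $O(e^{2h|k|})$, uniformly in $\theta$ and $E\in\overline{\mathcal U}$. Treating the terms with $\hat W$ as a source gives
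$$\|\xi\|\le C(|\xi_0|+|\xi_{-1}|)+C\|W\|_h\|\xi\|.$$
So for small $W$ a solution is determined by $(\xi_0,\xi_{-1})$. Also $\omega(\xi,\xi')$ differs from $\xi_0\xi'_{-1}-\xi_{-1}\xi'_0$ by $O(\|W\|_h\|\xi\|\|\xi'\|)$. Therefore $\omega$ does not vanish on any pair of independent solutions.

*Step 2: eigenvalues move with the phase.* Let $H_x\psi=E\psi$, with $\psi$ a real unit vector and $2x\notin\mathbb Z+\alpha\mathbb Z$. Put
$$\hat\psi(\theta)=\sum\psi_me^{2\pi im\theta},\qquad \xi_k(\theta)=e^{2\pi ikx}\hat\psi(\theta+k\alpha).$$
For almost every $\theta$, the sequence $\xi(\theta)$ is nonzero, grows at most linearly, and solves (2.5). The same holds for $\bar\xi(\theta)$.

Since $\xi_{k+1}(\theta)=e^{2\pi ix}\xi_k(\theta+\alpha)$, the integrable function $\omega(\xi,\bar\xi)$ is invariant under the rotation. By Parseval's identity its constant value is
$$\frac{v}{2\pi i},\qquad v=\sum_mV'(x+m\alpha)\psi_m^2 .$$
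If $v=0$, Step 1 gives $\bar\xi=c(\theta)\xi$ with $|c|=1$, and then $c(\theta+\alpha)=e^{4\pi ix}c(\theta)$. This contradicts the assumption on $x$. Hence $v\neq0$.

*Step 3.* Take two triples $(x',E',\psi')$ and $(x'',E'',\psi'')$ as in Step 2, close to $(x,E,\psi)$ in $\mathbb T\times\mathbb R\times\ell^2$. Then
$$(E''-E')\langle\psi',\psi''\rangle=\langle\psi',(H_{x''}-H_{x'})\psi''\rangle=(x''-x')(v+o(1)).$$
So the phase is locally a Lipschitz function of the energy on the set of such triples. By separability, the phases with an eigenvalue in $Z$ lie in a countable union of Lipschitz images of subsets of $Z$, up to a countable set. They form a null set. ∎

## 3. Landau bands at complex phase

In Sections 3 and 4, $\alpha$ is small and satisfies (1.1), and
$$h=\sqrt\alpha .$$
Constants depend only on $N,\kappa,\sigma$. The symbols $o(1)$ and $O(\alpha^\infty)$ refer to $\alpha\to0$. Neighborhoods of $V_0$ may depend on $\alpha$ in any way.

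Fix $j<N$. Let $\mathsf h_j$ be the normalized Hermite function, and put
$$g(x)=\hbar^{1/4}\mathsf h_j(2\pi x/\sqrt\hbar),\qquad\text{so that}\quad\alpha^{-1}\!\int g^2=1 .$$
Let $\Gamma$ be the circle of radius $\hbar$ concentric with $D_j$. Let $\Pi$ be the Riesz projection of $H$ associated with $\Gamma$. We view $H$ also as a difference operator on functions on $\mathbb R$, and put $\phi=\Pi g$ for $V=V_0$.

On the line $\operatorname{Im}z=h$, an $\alpha$-periodic function is a function of
$$u=e^{-2\pi i(z-ih)/\alpha},\qquad|u|=1 .$$
Let $\mathcal W$ be the Banach algebra of series $\sum\delta_ku^k$ with norm $\sum(1+|k|)|\delta_k|$. We write $\langle\cdot\rangle$ for the mean over the circle. The aim of this section is the following result.

**Theorem 3.1.** *There are $E_*\in\Sigma_0\cap D_j$, a real number $0\ne\rho=O(\alpha^\infty)$, and a holomorphic map $V\mapsto e_V\in\mathcal W$ near $V_0$, with $\|e_V-u\|=O(\alpha^\infty)$ and $e_V$ real for real $V$. The function $\mathcal E_V=E_*+\rho e_V$ and its derivative $\mathcal E'_V[W]$ satisfy:*

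*(a) For real $V$, the set $\Sigma_V\cap D_j$ lies in $\Delta=\{|E-E_*|<|\rho|/2\}$.*

*(b) For $E\in\Delta$,*
$$\operatorname{Tr}\big((E-H)^{-1}\Pi\big)=\alpha\Big\langle\frac1{E-\mathcal E_V}\Big\rangle,\qquad \operatorname{Tr}\big(W(E-H)^{-1}\Pi\big)=\alpha\Big\langle\frac{\mathcal E_V'[W]}{E-\mathcal E_V}\Big\rangle .$$

*(c) Put $TW(z)=\sum_m(\phi^2W)(z+m\alpha)$. Then $\|TW\|\le\alpha^{-C}\|W\|_h$ and*
$$\mathcal E'_{V_0}[W]=c_0^{-1}TW+O(\alpha^\infty)\|W\|_h\quad\text{in }\mathcal W,\qquad c_0=1+o(1).$$

### 3.1. The effective operator

We use two kinds of families of matrices:
$$A_z(m,m+n)=\sum_ka_{k,n}e^{2\pi ik(z+m\alpha)},\qquad B_z(l,l+n)=\sum_kb_{k,n}e^{2\pi ik(z-l)/\alpha}.$$
They form Banach algebras $\mathfrak A_y$ and $\mathfrak B_y$ under the norms
$$\|A\|_y=\sum(1+|k|)e^{2\pi y(|k|+|n|)}|a_{k,n}|,\qquad\|B\|_y=\sum(1+|k|)e^{2\pi y(|k|+|n|)/\alpha}|b_{k,n}| .$$
Since $e^{-2\pi h/\alpha}=O(\alpha^\infty)$,
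$$\|B\|_{y+h}\le\alpha^{-C}\quad\Longrightarrow\quad\|B-b_{0,0}\|_y=O(\alpha^\infty).\tag{3.1}$$

Lemma A.1 and Cauchy's estimates give $\|(E-H)^{-1}\|_{102h}\le\alpha^{-C}$ for $V=V_0$ and $E\in\Gamma$. Thus $\|\Pi\|_{102h}\le\alpha^{-C}$ at $V_0$. By a Neumann series, $\Pi\in\mathfrak A_h$ depends holomorphically on $V$ near $V_0$. Like $H$, it is a symmetric matrix.

On $L^2(\mathbb R)$, the operator $H$ with $V=V_0$ is the direct integral of the $H_x$. Taylor's formula gives $\|(H-4+(2j+1)\hbar)g\|=O(\hbar^2)\|g\|$. Hence
$$\alpha^{-1}\!\int(\phi-g)^2=o(1).\tag{3.2}$$
Together with Lemma A.1 and the symmetry $\Sigma_0=-\Sigma_0$, this shows that $\Sigma_0$ lies in the interior of $\mathcal D\cap\mathbb R$ and $I$, and meets each of these $2N+1$ pieces. Also $\Sigma_0\cap D_j$ is within $o(\hbar)$ of the center of $D_j$.

Put $R_z(m,l)=g(z+m\alpha-l)$. For $A\in\mathfrak A_y$, the family $B=R^tAR$ is of the second kind, with
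$$b_{k,n}=\frac1\alpha\int g(x)\,(Ag)(x-n)\,e^{-2\pi ikx/\alpha}dx .\tag{3.3}$$
If $A$ is the monomial of index $(k',n')$, this Gaussian integral is at most
$$C\exp\big(-c(|k-k'\alpha|^2+|n-n'\alpha|^2)/\alpha\big).$$
The Gaussian absorbs the ratio of the two weights, so
$$\|R^tAR\|_y\le C\|A\|_y\qquad(y\le102h).\tag{3.4}$$

Let $S=R^t\Pi R$. At $V_0$ its constant coefficient $c_0$ is $1+o(1)$, by (3.2). By (3.1) and (3.4), $\|S-c_0\|_{101h}=O(\alpha^\infty)$. So $S$ is invertible in $\mathfrak B_h$ for $V$ near $V_0$. Define
$$\Phi=\Pi R,\qquad\Phi^-=S^{-1}R^t\Pi,\qquad K=\Phi^-H\Phi .$$

**Lemma 3.2.** *The family $K\in\mathfrak B_h$ is holomorphic in $V$, and*
$$\Phi^-\Phi=1,\qquad\Phi\Phi^-=\Pi,\qquad H\Phi=\Phi K,\qquad\Phi^-H=K\Phi^- .$$
*At $V_0$, $K$ is within $O(\alpha^\infty)$ of a constant in $\mathfrak B_{100h}$, and $\nu(D_j)=\alpha$.*

*Proof.* The first identity is clear. We have $R^t(\Pi-\Phi\Phi^-)=0$. For $V=V_0$ and real $z$, Lemma A.1(ii) therefore gives the second identity. It extends analytically in $z$. For nearby $V$, the difference $\Pi-\Phi\Phi^-$ is an idempotent of small norm, hence zero. The other two identities follow.

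The bound on $K$ comes from (3.1) and (3.4). The entries of $\Phi$ and $\Phi^-$ are functions of $z+m\alpha-l$. Unfolding the integral gives
$$\nu(D_j)=\int_0^1(\Phi\Phi^-)_x(0,0)\,dx=\int_0^\alpha(\Phi^-\Phi)_x(0,0)\,dx=\alpha .\qquad∎$$

### 3.2. The dominant harmonic

Here $V=V_0$. Choose $E_*\in\Sigma_0\cap D_j$, and let $t$ be the diameter of $\Sigma_0\cap D_j$. This set is the spectrum of $K_x$ for real $x$. Hence
$$\|K-E_*\|_{100h}=O(\alpha^\infty).$$
The Thouless formula at $E_*$ gives $0\le\alpha\log t+\log8$, that is, $t\ge8^{-1/\alpha}$.

Let $b_{\mathbf k}$, $\mathbf k=(k,n)$, be the coefficients of $B=(K-E_*)/t$. Put $M=200\pi h/\alpha$.

**Proposition 3.3.** *We have $|b_{\mathbf k}|\le2$ for all $\mathbf k$, and*
$$|b_{-1,0}|\ge\tfrac1{10},\qquad|b_{\mathbf k}|\le8e^{-M|\mathbf k|_1/5}\quad\text{for }|\mathbf k|_1\ge2 .$$

*Proof. Step 1: the spectral radius.* Let $|y|,|\eta|\le100h$ and $z=x+iy$. Multiply the entries of $B_z$ by $e^{2\pi\eta n/\alpha}$. The resulting operator is
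$$B(\mathbf Y)=\sum b_{\mathbf k}e^{\mathbf k\cdot\mathbf Y}U_{\mathbf k},\qquad\mathbf Y=\tfrac{2\pi}\alpha(-y,\eta)\in[-M,M]^2,$$
where the $U_{\mathbf k}$ are unitary.

Suppose $L_0(E)>2\pi\max(|y|,|\eta|)$. By (2.2) the cocycle is UH at height $y$, and $(E-H_z)^{-1}$ stays bounded when its entries are multiplied by $e^{2\pi\eta n}$. The matrices $\Phi$ and $\Phi^-$ also stay bounded under the corresponding weights. So $\Phi^-(E-H_z)^{-1}\Phi$ inverts $E-K_z$ in the weighted space.

Consequently, if $(E-E_*)/t$ is in the spectrum of $B(\mathbf Y)$, then $L_0(E)\le\alpha|\mathbf Y|_\infty$. Also $E-E_*=O(\alpha^\infty)$. If $|E-E_*|>t$, the Thouless formula and $\nu(D_j)=\alpha$ give
$$L_0(E)=L_0(E)-L_0(E_*)\ge\alpha\log\frac{|E-E_*|-t}t-O(\alpha^\infty).$$
Thus the spectral radius of $B(\mathbf Y)$ is at most $3e^{|\mathbf Y|_\infty}$.

*Step 2: the higher coefficients.* We have $\sum|b_{\mathbf k}|e^{M|\mathbf k|_1}\le8^{1/\alpha}$. Put $d=4\log8/(\alpha M)$, and note that $6d\le M/100$. For $|\mathbf Y|_\infty\le3M/4$, the terms of $B(\mathbf Y)$ with $|\mathbf k|_1>d$ have total size at most $1$.

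Let $\mathbf Y_0$ be one of the points $(\pm M/2,\pm M/2)$. Choose $\mathbf k_*$ maximizing
$$\log|b_{\mathbf k}|+\mathbf k\cdot\mathbf Y_0+3|\mathbf k|_2^2\qquad\text{over }|\mathbf k|_1\le d .$$
Put $\mathbf Y=\mathbf Y_0+6\mathbf k_*$ and $\mu=|b_{\mathbf k_*}|e^{\mathbf k_*\cdot\mathbf Y}$. Then
$$|b_{\mathbf k}|e^{\mathbf k\cdot\mathbf Y}\le\mu e^{-3|\mathbf k-\mathbf k_*|_2^2}\qquad(|\mathbf k|_1\le d).$$
So $B(\mathbf Y)$ is within $\mu/2+1$ of $\mu$ times a unitary. Its spectral radius is therefore at least $\mu/2-1$.

By Step 1, $\mu\le8e^{0.51M}$. For $\mathbf k$ in the closed quadrant of $\mathbf Y_0$ we obtain $|b_{\mathbf k}|\le8e^{0.51M-0.49M|\mathbf k|_1}$. This implies the bound for $|\mathbf k|_1\ge2$.

*Step 3: the first coefficients.* For real $x$, the operators $\Phi_x$ and $\Phi_x^-$ have norm $1+o(1)$. Hence $\|B_x\|\le2$, and so $|b_{\mathbf k}|\le2$.

Consider the unitary Fourier transform with kernel $\alpha^{-1/2}e^{-2\pi ixx'/\alpha}$. It commutes with $H$ and has $g$ as an eigenfunction. It cyclically permutes the translations by $\pm1$ and the multiplications by $e^{\pm2\pi ix/\alpha}$. By (3.3), the four coefficients of $SB=t^{-1}R^t(H-E_*)\Pi R$ with $|\mathbf k|_1=1$ have equal modulus. The same then holds for $B$, up to $O(\alpha^\infty)$.

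The spectrum of $B_x$ has diameter $1$, so $\|B_x-b_{0,0}\|\ge1/2$. With Step 2 this gives $4|b_{-1,0}|\ge1/2-O(\alpha^\infty)$. ∎

### 3.3. Proof of Theorem 3.1

By (2.1) and the parity of $g$, the coefficients of $K$ satisfy $\overline{b_{k,n}}=b_{k,-n}$ for real $V$. Put
$$\rho=t\,b_{-1,0}\,e^{2\pi h/\alpha}.$$
This number is real, and $|\rho|\le\|K_{V_0}-E_*\|_h=O(\alpha^\infty)$. Since $|\rho|\gg t$, (a) holds for $V$ near $V_0$.

Restriction to $\operatorname{Im}z=h$ maps $\mathfrak B_h$ with norm at most one into the algebra $\mathfrak C_1$ of Appendix B. By Proposition 3.3,
$$(K-E_*)/\rho=u+O(\alpha^\infty)\quad\text{in }\mathfrak C_1$$
at $V_0$, and hence near $V_0$. By (1.1), Lemma B.1 applies with $\gamma=c\alpha^{2\sigma}$. It gives $e_V$ and $Q=1+O(\alpha^\infty)$, both holomorphic in $V$, with $KQ=Q\mathcal E_V$. Here $\mathcal E_V$ is regarded as the diagonal matrix with entries $\mathcal E_V(z-l)$.

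Put $\Psi=\Phi Q$ and $\Psi^-=Q^{-1}\Phi^-$. Then
$$H\Psi=\Psi\mathcal E_V,\qquad\Psi^-H=\mathcal E_V\Psi^-,\qquad\Psi^-\Psi=1,\qquad\Psi\Psi^-=\Pi .$$
Differentiate the first identity, multiply by $\Psi^-$, and take the diagonal. This gives
$$\mathcal E_V'[W]=(\Psi^-W\Psi)(0,0).\tag{3.5}$$
For $E\in\Delta$ we have $(E-H)^{-1}\Pi=\Psi(E-\mathcal E_V)^{-1}\Psi^-$. Unfolding the trace as in Lemma 3.2 and using (3.5) proves (b).

Finally, at $V_0$,
$$\Psi^-W\Psi=Q^{-1}S^{-1}(R^t\Pi W\Pi R)\,Q .$$
The bracket has norm at most $\alpha^{-C}\|W\|_h$ by (3.4), and its $(0,0)$ entry is $TW$. This proves (c). ∎

## 4. Prescribing the Lyapunov exponent

In view of Lemma 2.1(i) and the location of $\Sigma_0$ found in Section 3.1, Theorem B follows from this more precise statement.

**Theorem 4.1.** *Under the assumptions of Theorem B, there is an analytic arc of real potentials $V_s\in\mathcal P_h$ through $V_0$ such that, for small $s$,*
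$$w_{V_s}=sf\quad\text{on }\Sigma_{V_s}\cap\mathcal D,\qquad|w_{V_s}-sf|\le\varepsilon|s|\quad\text{on }\Sigma_{V_s}\cap I .$$

### 4.1. The boundary values of $w_V$

Fix $j$ as in Section 3. For $E$ inside $\Gamma$ put
$$G_V(E)=(E-H)^{-1}(1-\Pi)=\frac1{2\pi i}\oint_\Gamma\frac{(\zeta-H)^{-1}}{\zeta-E}\,d\zeta .$$
This is holomorphic in $(V,E)$, and bounded by $\alpha^{-C}$ for $E\in D_j$. For $V=V_0+W$ define
$$r_V(E)=c_1+\int_{E_*}^E\operatorname{Tr}G_{V_0}(E')\,dE'-\int_0^1\operatorname{Tr}\big(WG_{V_0+sW}(E)\big)\,ds .$$
Let $\Lambda_e$ be the function of Appendix C. For a suitable real constant $c_1$,
$$w_V(E)=\alpha\,\Lambda_{e_V}\Big(\frac{E-E_*}\rho\Big)+r_V(E)\qquad(E\in\Delta\cap\mathcal U).\tag{4.1}$$

To see this, choose $c_1$ so that the right side vanishes at $(V_0,E_*)$. At $V_0$, its derivative in $E$ is $\operatorname{Tr}(E-H)^{-1}$, by Theorem 3.1(b). This is zero near $E_*$ by Lemma 2.1(ii), so the right side vanishes identically at $V_0$. Its derivative along $s\mapsto V_0+sW$ is $-\operatorname{Tr}(W(E-H)^{-1})$, again by Theorem 3.1(b). Comparing with (2.4) proves (4.1).

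We use (4.1) to extend $w_V$ holomorphically to the inside of the curve $\mathcal E_V$. By Lemma C.1 it is continuous up to the curve. Let $P_+$ be the projection of $\mathcal W$ onto the span $\mathcal W_+$ of the nonnegative powers of $u$. Define
$$\mathcal F_j(V)=P_+(w_V\circ\mathcal E_V)=P_+\big(\alpha\,\mathcal C(e_V)+r_V\circ\mathcal E_V\big).\tag{4.2}$$
By Lemma C.1 and the holomorphic functional calculus in $\mathcal W$, the map $\mathcal F_j$ is holomorphic. It sends real potentials to real series, and $\mathcal F_j(V_0)=0$.

We need two formulas for its derivative $\mathcal F_j'$ at $V_0$. First,
$$\frac{c_0\rho}\alpha\,\mathcal F_j'[W]=P_+(u^{-1}T_jW)+O(\alpha^\infty)\|W\|_h ,\tag{4.3}$$
where $T_j$ is the operator $T$ of the $j$-th band. Indeed, Lemma C.1 and Theorem 3.1(c) give the contribution of $\mathcal C(e_V)$. The derivative of $r_V\circ\mathcal E_V$ is at most $\alpha^{-C}\|W\|_h$, and it is multiplied by $\rho/\alpha=O(\alpha^\infty)$.

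Second, suppose the derivative of $w_V$ in the direction $W$ is a polynomial $p$. Then
$$\mathcal F_j'[W]=P_+(p\circ\mathcal E_{V_0}).\tag{4.4}$$
To prove this, extend $e_V$ to the closed disc as in Appendix C. The function $w_V(\mathcal E_V(u))$ is continuous in $(V,u)$ and holomorphic in $V$. By Cauchy's formula, its derivative in $V$ is continuous in $u$. For $|u|<1$ this derivative is $p(\mathcal E_{V_0}(u))$, because $w_{V_0}\equiv0$. Let $|u|\to1$.

For the lower bands put $\tilde V(z)=-V(z+\frac12)$. This involution fixes $V_0$. The operator $H_{\tilde V,\alpha,z}$ is conjugate to $-H_{V,\alpha,z+1/2}$, so $w_{\tilde V}(E)=w_V(-E)$. Set
$$\mathcal F(V)=\big(\mathcal F_j(V),\mathcal F_j(\tilde V)\big)_{0\le j<N}\in\mathcal W_+^{2N}.$$

### 4.2. Surjectivity

**Proposition 4.2.** *The derivative of $\mathcal F$ at $V_0$ has a bounded right inverse $\mathcal R$ that sends real series to real potentials.*

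*Proof.* Let $\phi_j$ be the function $\phi$ of the $j$-th band, and put $\Omega_j(\xi)=\alpha^{-1}\int\phi_j^2e^{-2\pi i\xi x}dx$. For every integer $k'$,
$$T_j\big(e^{-2\pi ik'z}\big)=\sum_k\Omega_j(k'-k/\alpha)\,e^{2\pi kh/\alpha}u^k .\tag{4.5}$$
Since $\|\Pi\|_{2h}\le\alpha^{-C}$, we may shift the contour by $2h$. This gives
$$|\Omega_j(\xi)|\le\alpha^{-C}e^{-4\pi h|\xi|}.\tag{4.6}$$
By (3.2), for fixed real $\xi$,
$$\Omega_j(\xi/h+O(1))=\int\mathsf h_j(v)^2\cos(\sq{}\xi v)\,dv+o(1),\qquad \sq{}:=\sqrt{2\pi}.$$

The even functions $\mathsf h_j^2$, $j<N$, are linearly independent, and so are their Fourier transforms. Hence there are real numbers $\xi_i$ and $c_{ij}$, $1\le i\le N$, independent of $\alpha$, with
$$\sum_ic_{ij}\int\mathsf h_{j'}(v)^2\cos(\sqrt{2\pi}\,\xi_iv)\,dv=\delta_{jj'}.$$
For $k\ge1$ put $k_i=\lfloor k/\alpha+\xi_i/h\rfloor$ and
$$W_{j,k}=e^{-2\pi kh/\alpha}\sum_ic_{ij}\big(\cos2\pi k_iz+\cos2\pi(k_i+1)z\big).$$
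Then $\|W_{j,k}\|_h\le Ck/\alpha$.

By (4.5), the coefficient of $u^k$ in $T_{j'}W_{j,k}$ is $\delta_{jj'}+o(1)$. In $\tilde W_{j,k}$ the two cosines of each pair have opposite signs, so the coefficient of $u^k$ in $T_{j'}\tilde W_{j,k}$ is $o(1)$. In both cases, by (4.6), the coefficient of $u^{l}$ with $1\le l\ne k$ is at most $\alpha^{-C}e^{-2\pi h|l-k|/\alpha}$. All these estimates are uniform in $k$.

The norm of $u^{k-1}$ in $\mathcal W$ is $k$. Send this basis vector to $W_{j,k}$ in the $j$-th upper component of $\mathcal W_+^{2N}$, and to $\tilde W_{j,k}$ in the $j$-th lower component. As $\mathcal W_+$ is a weighted $\ell^1$ space, this defines an operator $\mathcal R_0$ of norm $O(1/\alpha)$.

Multiply each component of $\mathcal F'$ by its factor $c_0\rho/\alpha$. By (4.3), the composition with $\mathcal R_0$ is then the identity plus an operator of norm $o(1)$. A Neumann series gives $\mathcal R$. ∎

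### 4.3. Proof of Theorem 4.1

Now $\alpha$ and $\mathcal R$ are fixed, and constants may depend on them. The compact set $\mathcal D\cup I$ has connected complement. By Mergelyan's theorem, for any $\varepsilon'>0$ there is a real polynomial $p$ with $|f-p|\le\varepsilon'$ on this set. By Lemma 2.1(ii), $p$ is the derivative of $w_V$ in the direction of a real trigonometric polynomial $W_0$.

Put $\tilde f(E)=f(-E)$, and let $\mathcal E_{V,j}$ be the curve of the $j$-th band. For real $s$ and real $\chi\in\mathcal W_+^{2N}$, let $V=V_0+sW_0+\mathcal R\chi$. Consider the system
$$\mathcal F_j(V)=sP_+(f\circ\mathcal E_{V,j}),\qquad\mathcal F_j(\tilde V)=sP_+(\tilde f\circ\mathcal E_{\tilde V,j})\qquad(0\le j<N).$$
It is analytic and holds at $(s,\chi)=(0,0)$, where its derivative in $\chi$ is the identity. The implicit function theorem gives an analytic solution $\chi(s)$. Let $V_s$ be the corresponding potential.

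By Lemma C.2, $w_{V_s}=sf$ inside each of the upper curves, and likewise for the lower bands. By Theorem 3.1(a), this equality holds on $\Sigma_{V_s}\cap\mathcal D$.

By (4.4), the components of $\chi'(0)$ are $P_+((f-p)\circ\mathcal E_{V_0,j})$ and their lower analogues. Each curve is close in $\mathcal W$ to a constant interior to its disc. The functional calculus therefore gives $\|\chi'(0)\|\le C\varepsilon'$. Hence, uniformly on a compact neighborhood of $\Sigma_0$ in $\mathcal U$,
$$w_{V_s}=sp+O(\varepsilon's)+O(s^2).$$
The constant in $O(\varepsilon's)$ does not depend on $p$. Taking $\varepsilon'$ small, and then $s$ small, proves the estimate on $I$. ∎

## 5. Coexistence of ac, sc and pp components: proof of Theorem A

### 5.1. Reduction to a small frequency

Let $\alpha$ be Diophantine with constants $\kappa,\sigma$. Let $q$ be the denominator of a continued fraction convergent, and put $\alpha'=\operatorname{dist}(q\alpha,\mathbb Z)\le1/q$.

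For $l\ne0$, let $k$ be the integer nearest to $l/\alpha'$. Then $0<|k|\le2|l|/\alpha'$, and
$$\operatorname{dist}(l/\alpha',\mathbb Z)\ge\operatorname{dist}(kq\alpha,\mathbb Z)\ge\kappa(q|k|)^{-\sigma}\ge2^{-\sigma}\kappa\,\alpha'^{\,2\sigma}|l|^{-\sigma}.$$
So for large $q$ the Diophantine frequency $\alpha'$ satisfies the assumptions of Theorem B, with $2^{-\sigma}\kappa$ in place of $\kappa$.

If $v$ is even and $V(x)=v(qx)$, then $H_{V,\alpha,x}=H_{v,\alpha',\pm qx}$. It is therefore enough to realize the word at the frequency $\alpha'$.

### 5.2. Choice of the profile

The real points of $\mathcal D\cup I$ form $2N+1$ disjoint intervals, with $I$ in the middle. Divide them into $N$ consecutive nonempty groups. If some letter $\mathsf t_i$ differs from sc, arrange that $I$ belongs to the $i$-th group. This is possible because there are $N$ intervals on each side of $I$. Let $I_1<\dots<I_N$ be the convex hulls of the groups.

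If all letters are sc, take $v=V_0$. Then $w_v=0$, and Proposition 2.4 applies to each $I_i$.

Otherwise, let $f$ equal $-1$, $0$ or $1$ on the pieces of the $i$-th group, according as $\mathsf t_i$ is ac, sc or pp. Apply Theorem 4.1 with $\varepsilon=1/2$, and take $v=V_s$ for a small $s>0$. The intervals $I_i$ cover $\Sigma_v$, each meets it, and their endpoints are not in it.

On $\Sigma_v\cap I_i$ the function $w_v$ is negative, identically zero or positive, according to the letter. By Lemma 2.1, the energies there are respectively subcritical, critical, or supercritical with acceleration one. Theorem 2.2, Proposition 2.4 and Theorem 2.3 give the three spectral types. ∎

## Appendix A. Harmonic approximation

Here $V=V_0$ and $h=\sqrt\alpha$. Put $H_z^\eta(m,m')=e^{2\pi\eta(m'-m)}H_z(m,m')$.

**Lemma A.1.** *(i) Let $\mathcal K\subset\mathbb C$ be compact and contain no odd positive integer. For small $\alpha$, all $\lambda\in\mathcal K$ and $|\operatorname{Im}z|,|\eta|\le103h$,*
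$$\|(4-\hbar\lambda-H_z^\eta)^{-1}\|\le C/\hbar .$$
*(ii) For small $\alpha$ and real $x$, the operator $R_x^t$ is injective on the range of $\Pi_x$.*

*Proof.* Write $z=x+iy$ and $\mathcal L=(4-H_z^\eta)/\hbar$. The adjoint of $\mathcal L$ has the same form. If (i) fails along a sequence $\alpha\to0$, we may therefore assume there are unit vectors $\psi$ with $\|(\mathcal L-\lambda)\psi\|\to0$. We may also assume that $\lambda$, $a=2\pi y/\sqrt\hbar$ and $b=2\pi\eta/\sqrt\hbar$ converge.

If (ii) fails, take unit vectors in the range of $\Pi_x$ with $R_x^t\psi=0$. By (i), they satisfy the same relation with $\lambda=2j+1$ and $a=b=0$.

A direct computation gives $\operatorname{Re}\langle\mathcal L\psi,\psi\rangle\ge\mathcal Q(\psi)-C\|\psi\|^2$, where
$$\mathcal Q(\psi)=\hbar^{-1}\sum_m\Big(|\psi_{m+1}-\psi_m|^2+4\sin^2\pi(x+m\alpha)\,|\psi_m|^2\Big).$$
So $\mathcal Q(\psi)$ is bounded.

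Choose a smooth function $\chi$, supported in $(-\frac23,\frac23)$ and equal to $1$ near $0$, with $\sum_l\chi(\cdot-l)^2=1$. Put $\chi_l(m)=\chi(x+m\alpha-l)$. Then
$$\sum_l\|[\mathcal L,\chi_l]\psi\|^2\le C\Big(\sum_m|\psi_{m+1}-\psi_m|^2+\alpha\Big)=O(\alpha).$$
Hence for some $l$ the normalized vector $\psi'=\chi_l\psi/\|\chi_l\psi\|$ satisfies $\|(\mathcal L-\lambda)\psi'\|\to0$.

In case (ii), the Gaussian decay of $g$ also gives $\sum_l|\langle R(\cdot,l),\chi_l\psi\rangle|^2\to0$. We can then choose $l$ so that, in addition, $\langle R(\cdot,l),\psi'\rangle\to0$.

Interpolate the values $\hbar^{-1/4}\psi'_m$ linearly between the points $v_m=2\pi(x+m\alpha-l)/\sqrt\hbar$. Since $\mathcal Q(\psi')$ is bounded, the resulting functions $F$ are bounded in $H^1(\mathbb R)$, and $vF$ is bounded in $L^2$. A subsequence converges in $L^2$ to a unit vector $F$ with
$$-(\partial_v+b)^2F+(v+ia)^2F=\lambda F .$$
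The function $e^{bv}F$ solves Weber's equation in the variable $v+ia$ and is recessive at both ends. So $\lambda$ is an odd positive integer, which proves (i). In case (ii), $F$ is a multiple of $\mathsf h_j$ and is orthogonal to $\mathsf h_j$, a contradiction. ∎

## Appendix B. Diagonalization without loss of regularity

Let $\mathsf q=e^{2\pi i/\alpha}$. Let $\mathfrak C_r$ be the Banach algebra of sums $P=\sum P_n(u)Y^n$, where $P_n\in\mathcal W$ and $Yb(u)=b(\mathsf qu)Y$, with norm $\sum e^{r|n|}\|P_n\|$.

**Lemma B.1.** *Suppose $|1-\mathsf q^n|\ge\gamma|n|^{-\sigma}$ for all $n\ne0$, with $\gamma\le1$. If $\|k-u\|_1\le\epsilon\le c(\sigma)\gamma^2$, there are $e\in\mathcal W$ and $Q\in\mathfrak C_{1/2}$, holomorphic in $k$, with*
$$kQ=Qe,\qquad\|e-u\|\le C\epsilon,\qquad\|Q-1\|_{1/2}\le C\gamma^{-2}\epsilon .$$
*If the coefficients of $k$ satisfy $\overline{k_{p,n}}=k_{p,-n}$, then $e$ is real.*

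*Proof.* Let $e=u+\delta$ with $\|\delta\|\le1/4$. Then
$$e(u)-e(\mathsf q^nu)=(1-\mathsf q^n)\,u\,(1+d_n),\qquad d_n=\sum_p\delta_p\frac{1-\mathsf q^{np}}{1-\mathsf q^n}u^{p-1}.$$
The moduli of the coefficients of $d_n$ sum to at most $1/4$, and $\|d_n\|\le|1-\mathsf q^n|^{-1}$. Leibniz's rule gives $\|d_n^{\,i}\|\le i\,4^{1-i}\|d_n\|$. Hence
$$\big\|\big(e-e(\mathsf q^n\cdot)\big)^{-1}\big\|\le C\gamma^{-2}|n|^{2\sigma}.$$

For $k=e+P$ put
$$Z=\sum_{n\ne0}\frac{P_n}{e(\mathsf q^n\cdot)-e}\,Y^n .$$
Then $eZ-Ze=P_0-P$, and $\|Z\|_{r-\theta}\le C\gamma^{-2}\theta^{-2\sigma}\|P\|_r$. Moreover,
$$(1+Z)^{-1}k(1+Z)=(e+P_0)+(1+Z)^{-1}(PZ-ZP_0).$$
The new error is at most $C\gamma^{-2}\theta^{-2\sigma}\|P\|_r^2$ in $\mathfrak C_{r-\theta}$.

Start from $e=u$ and $r=1$, and take $\theta=2^{-i-2}$ at step $i\ge0$. The iteration converges quadratically when $\gamma^{-2}\epsilon$ is small, and gives the stated bounds. Each step is holomorphic in $k$. Each step also commutes with the antilinear automorphism $k_{p,n}\mapsto\overline{k_{p,-n}}$. ∎

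## Appendix C. A Cauchy integral on a moving curve

Let $e=u+\delta\in\mathcal W$ with $\|\delta\|<1/4$. Extend $e$ to $|u|\le1$ by replacing $u^{-k}$ with $\bar u^k$ for $k>0$. The extension of $\delta$ is $\frac14$-Lipschitz. So $e$ maps the closed disc homeomorphically onto the closed region bounded by the $C^1$ curve $e$.

For $\zeta$ inside this curve define the holomorphic function
$$\Lambda_e(\zeta)=\Big\langle\log\frac{e(v)-\zeta}{v}\Big\rangle ,$$
where the mean is over $|v|=1$, and the branch is continued from the principal one at $\zeta=0$. Its derivative in $\zeta$ is $\langle(\zeta-e)^{-1}\rangle$. Its derivative in $e$, in the direction $\dot e$, is $\langle\dot e/(e-\zeta)\rangle$.

**Lemma C.1.** *The function $\Lambda_e(e(u))$ extends to a continuous function of $e$ and $|u|\le1$. Its restriction $\mathcal C(e)$ to the circle is a holomorphic map into $\mathcal W$ that preserves real series, and*
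$$\mathcal C'(e)[\dot e]=P_+(u^{-1}\dot e)+O(\|\delta\|\,\|\dot e\|).$$

*Proof.* For $|u|<1$ we have $\langle\log(1-u/v)\rangle=0$. Hence
$$\Lambda_e(e(u))=\Big\langle\log\Big(1+\frac{\delta(v)-\delta(u)}{v-u}\Big)\Big\rangle .$$
The quotient is bounded by $1/4$, so continuity follows by dominated convergence.

Now let $|u|=1$. Up to sign, $(v^k-u^k)/(v-u)$ is a sum of $|k|$ monomials $v^iu^{k-1-i}$ with distinct $i$. Consider a product of $p$ such quotients, with nonzero indices $k_1,\dots,k_p$. Its mean in $v$ is an integer multiple of $u^{\sum(k_i-1)}$. The integer has modulus at most $\prod|k_i|/\max|k_i|$. The norm of this mean in $\mathcal W$ is therefore at most $3p\prod|k_i|$.

It follows that the $p$-th term of the logarithmic series has norm at most $3\|\delta\|^p$. The first term is $P_+(u^{-1}\delta)$. The derivative bound follows by Cauchy's estimate. ∎

**Lemma C.2.** *Let $F$ be holomorphic inside the curve $e$ and continuous up to it. If $F\circ e\in\mathcal W$ and $P_+(F\circ e)=0$, then $F=0$.*

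*Proof.* The function $F\circ e$ extends holomorphically to $|u|>1$ and vanishes at infinity. It traces a $C^1$ loop, whose image has zero area. Let $c$ lie off this loop.

The winding number of the loop about $c$ equals the number of solutions of $F=c$. It also equals minus the number of $c$-points of the exterior extension. So both numbers are zero.

Thus $F$ takes values in a set of zero area, and is constant. The constant is $0$ because $P_+(F\circ e)=0$. ∎
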